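# The upper tail of the minimum modulus for random trigonometric polynomials, and the number of flat Littlewood polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cook and Nguyen proved that $n$ times the minimum modulus $m_n$ of a normalized random trigonometric polynomial has a universal exponential limit law. For bounded real coefficients we show that this law persists up to the large deviation scale: $\log \mathbf P(m_n>\tau/n)\sim-\sqrt{\pi/3}\,\tau$ for all $1\le\tau=o(n)$. The estimate is uniform, covers small constant values of $\tau/n$, and allows a simultaneous upper bound on the modulus. Hence there are at least $(2-\varepsilon)^d$ flat Littlewood polynomials of each large degree $d$, with flatness constants depending only on $\varepsilon$. The main tool is a bound on the characteristic function of the values of the polynomial at linearly many points.

## 1. Introduction

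Let $F_d(z)=\sum_{j=0}^d\xi_jz^j$ be a Kac polynomial, with iid coefficients. A polynomial with coefficients $\pm1$ is called a Littlewood polynomial. Littlewood [Lit] raised two questions about its modulus on the unit circle. How small is the minimum for a typical choice of signs? And can the signs be chosen so that the polynomial is *flat*, meaning that
$$\delta\sqrt d\le |F_d(z)|\le\Delta\sqrt d\qquad\text{for all }|z|=1,\tag{1.1}$$
with $\delta,\Delta>0$ independent of $d$?

Work of Konyagin [Kon] and Konyagin and Schlag [KS] placed the typical minimum at the scale $d^{-1/2}$. Following [CN], we write
$$P_n(x)=\frac1{\sqrt{2n+1}}\sum_{j=-n}^n\xi_je^{ijx},\qquad m_n=\min_{x\in\mathbb R}|P_n(x)|.$$
Yakir and Zeitouni found the limit law for Gaussian coefficients, and Cook and Nguyen showed that it is universal.

**Theorem 1.1** ([YZ], [CN]). *If the $\xi_j$ are iid real sub-Gaussian variables of mean zero and variance one, then $nm_n$ converges in distribution to an exponential law that does not depend on the law of $\xi_j$.*

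Balister, Bollobás, Morris, Sahasrabudhe and Tiba [BBMST] answered the second question by constructing flat Littlewood polynomials. A recent preprint [OAI] obtains (1.1) with $\delta$ and $\Delta$ arbitrarily close to $1$.

These results concern opposite ends of the function $\tau\mapsto\mathbf P(m_n>\tau/n)$. Theorem 1.1 treats bounded $\tau$, while (1.1) requires $\tau\asymp n$. Extrapolating the exponential law predicts that a proportion $e^{-O(\delta d)}$ of all sign patterns satisfy the lower bound in (1.1). This is beyond the method of [CN], which compares joint distributions at a fixed number of points. It is also beyond the construction of [BBMST], whose symmetry constraints leave only $O(2^{d/2})$ sign patterns. We prove the prediction, with the sharp constant.

**Theorem 1.2** (Main result). *Let the $\xi_j$ be iid bounded real variables of mean zero and variance one, and let $\lambda=\sqrt{\pi/3}$. There is $c>0$ such that, uniformly for $1\le\tau\le cn$,*
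$$\log\mathbf P\Big(m_n>\frac\tau n\Big)=-\Big(\lambda+O\Big(\frac1{\log(n/\tau)}\Big)\Big)\tau .$$
*The same formula holds for the event that $m_n>\tau/n$ and $\max_x|P_n(x)|\le(n/\tau)^{21}$.*

Take $\tau/n$ constant. One additional coefficient changes a Littlewood polynomial by at most $1$ on the circle, so we obtain a count in every degree.

**Corollary 1.3.** *Let $\delta>0$ be sufficiently small and let $d\ge d_0(\delta)$. The number of Littlewood polynomials of degree $d$ satisfying (1.1) with $\Delta=\delta^{-22}$ is*
$$2^d\exp\Big(-\Big(\sqrt{\pi/12}+O\Big(\frac1{\log(1/\delta)}\Big)\Big)\delta d\Big).$$
*In particular, for every $\varepsilon\in(0,1)$ there are $\delta,\Delta>0$ such that at least $(2-\varepsilon)^d$ Littlewood polynomials satisfy (1.1) for all large $d$.*

The proof uses neither Theorem 1.1 nor any known construction of flat polynomials. It does not identify the exact exponential rate at a fixed value of $\tau/n$.

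**Remark 1.4.** For complex Gaussian coefficients the rate in [YZ] is $2\sqrt{\pi/3}$. For real coefficients $|P_n|$ is even, which halves the rate. The complex constant is quoted in [CN] for both cases; this does not affect the universality theorem proved there.

### 1.1 Some comments on the proof

Put $\delta=\tau/n$. Typically $|P_n|$ dips below $\delta$ on about $\delta n$ arcs. Changing a proportion $\rho$ of the coefficients disturbs all values by about $\sqrt\rho$, so discrepancy theory lets us repair only about $\delta^2n$ arcs. The main task is to show that, with probability about $e^{-\lambda\tau}$, there are at most $\delta^{2+c}n$ dips.

We give each complex zero $p$ of a slightly smoothed polynomial a weight $1+zG(p)$. The function $G$ equals $-1$ at zeros that cause a dip. A small correction further from the real axis makes many moments of $G$ vanish. We show that the expected product of the weights is essentially a polynomial in $z$ of size at most $\exp(\delta^{100}n)$ on a disc. It is at least $1$ at $z=0$, so by subharmonicity it cannot be very small at all points near $z=1$. This produces the required polynomials without constructing them. The step is in the spirit of approximate inclusion–exclusion [LN] and of [BE].

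To bound the expected product we must control characteristic functions at linearly many points. As in [Hal, KS, CN], the obstruction is a trigonometric sum whose values lie near a lattice. We count such sums. Once a short initial segment is known, a linear predictor followed by rounding tracks the rest, and needs only a few corrections. The corrections are thinned at random, as in Maurey's empirical method [Pis]. The cost of describing the sum is then far below the entropy of its frequencies.

The final repair uses Spencer's theorem twice, following [BBMST], together with a two-stage choice of perturbations modelled on Donaldson's [Don].

### 1.2 Organization

Section 2 reduces Theorem 1.2 to three propositions. Section 3 states the key estimate, Theorem 3.3. The propositions and the main result are deduced from it in Sections 4–6. Section 7 counts trigonometric sums near a lattice, and Section 8 proves Theorem 3.3.

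### 1.3 Notation

The constants $C,c>0$, and those implied by $O(\cdot)$ and $\ll$, depend only on the law of $\xi_j$. From now on $\delta$ is below a small constant, $\delta\ge1/(2n)$, and
$$\ell=\log(1/\delta),\quad \tau=\delta n,\quad D=\ell^5,\quad \sigma=\delta^{1.005},\quad N=2n+1.$$
We write $A\lesssim B$ for $|A|\le\ell^{O(1)}B$. The Euclidean norm is $|\cdot|$, and $\|\cdot\|_{\mathbb R/\mathbb Z}$ is the distance to the nearest integer. On $\mathbb C^d$ we put $t\cdot a=\operatorname{Re}\sum\bar t_ia_i$.

For $v\in\mathbb R^N$ and $s\in\mathbb C$ let
$$f_v(s)=N^{-1/2}\sum_{j=-n}^nv_je^{ijs/n}.$$
Thus $P_n(x)=f_\xi(nx)$, and by symmetry it suffices to study $|f_v|$ on $[0,\pi n]$. Let $\langle r_i,v\rangle$, $1\le i\le40n$, be the real and imaginary parts of $f_v$ at $20n$ equally spaced points of a period. The inequalities of Bernstein and Parseval give
$$\|f_v\|_\infty\ll\max_i|\langle r_i,v\rangle|,\qquad\sum_i\langle r_i,v\rangle^2\ll|v|^2,\qquad|r_i|_\infty\le N^{-1/2}.\tag{1.2}$$

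Partition $[D,\pi n-D]$ into intervals of length between $D$ and $2D$, called *blocks*. The *end arcs* are $[0,4D]$ and $[\pi n-4D,\pi n]$. For an interval $J$, let $q_J(g)$ be the area integral of $|g|^2$ over the $5$-neighborhood of $J$ in $\mathbb C$. For disjoint intervals $J\subset[0,\pi n]$ of length at least $1$,
$$\sum_Jq_J(f_v)\ll|v|^2,\tag{1.3}$$
and the quadratic form $v\mapsto q_J(f_v)$ has trace $O(|J|)$. If $g$ is entire, then $g,g',g''\ll q_J(g)^{1/2}$ within distance $4.5$ of $J$.

Fix an even function $\varpi:\mathbb R\to[0,1]$ of Gevrey class $2$, supported in $[-1/2,1/2]$ and equal to $1$ near $0$. For bounded $y\in\mathbb R$ and bounded integers $a\ge0$, the Fourier transform of $\varpi(\theta)\theta^ae^{y\theta}$ is $O(e^{-c\sqrt{|x|}})$. We write $\varpi v$ for the vector $(\varpi(j/n)v_j)_j$.

## 2. Preliminary reductions

Let $\gamma$ be a standard Gaussian vector in $\mathbb R^N$, independent of $\xi$. Put
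$$X=\xi+\sigma\gamma,\qquad f=f_X.$$
We say that a zero $p$ of $f$ lies in an interval $J$ if $\operatorname{Re}p\in J$. The blocks contain at most $2n$ zeros in total. For a function $G$ on $\mathbb R\times\mathbb C$ we abbreviate $G(p)=G(\operatorname{Im}p,f'(p))$. We write $e_d$ for the $d$th elementary symmetric function, and $e_d(J;G)$ for its value on $(G(p))_{p\in J}$.

### 2.1 Passage to weighted zeros

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\beta_0=\delta^{0.35}$ and $\beta_1=\delta^{0.002}$. For $i=0,1$ define
$$b_i(y,w)=\chi\Big(1+\ell\Big(\frac{|yw|}\delta-1\Big)\Big)\Big(1-\chi\Big(\frac{|w|}{\beta_i}\Big)\Big)\chi\Big(\frac{|w|}{D^2}\Big),$$
$$H_i(y,w)=\frac{\mathbf 1_{|y|\le1/2}}{(1+\delta^{-1.998}|yw|^2)^{1/2}}\Big(1-\chi\Big(\frac{2|w|}{\beta_i}\Big)\Big)\chi\Big(\frac{|w|}{2D^2}\Big).$$
To first order, a zero $p$ produces a real local minimum of height $|\operatorname{Im}p|\,|f'(p)|$. So $b_i$ detects dips below $\delta$ that are traversed at speed at least about $\beta_i$.

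Let $m=10^7$. Fix a smooth real function $K$, supported in $[1,2]$, with $\int K=1$ and $\int y^jK(y)\,dy=0$ for $1\le j<m$. Put $K_r(y)=K(y/r)/r$. Convolving in $y$, define
$$\kappa_0=b_0*K_{\delta^{0.36}},\qquad\kappa_1=b_1*K_{\delta^{0.36}},\qquad\kappa_2=b_1*K_{\delta^{0.003}}.$$
These functions are $O(\delta^{0.29})$, $O(\delta^{0.638})$ and $O(\delta^{0.995})$ respectively, and each is $O(\delta/|yw|)$. For $i=0,1$ the supports of $\kappa_i$ and $b_i$ are disjoint. The functions
$$G_i=\kappa_i-b_i$$
therefore satisfy $G_i\ge-1$ and $|G_i|\le2H_i$. Let $Y_i=\sum_p\kappa_i(p)$, summed over the zeros in all blocks.

We truncate the product of weights on each block. Suppose that $G\ge-1$, $|G|\le2H$ and $0\le H\le1$. With $K_0$ a large absolute constant, put
$$S_I=e_1(I;H),\qquad E_I=e_{201}(I;H),\qquad W_I(z)=\sum_{d=0}^{200}z^de_d(I;G)+K_0E_I.\tag{2.1}$$

**Lemma 2.1.** *Let $z\in[0,1]$ and $\Pi_I=\prod_{p\in I}(1+zG(p))$. If $S_I\le401$, then $\Pi_I\le W_I\le\Pi_I+2K_0E_I$. If $S_I>401$, then $2\le W_I\le2K_0E_I$.*

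*Proof.* In the first case, the terms of $\Pi_I$ of degree above $200$ have total modulus at most $2^{201}e^{2S_I}E_I$. In the second case, the inequality $(d+1)e_{d+1}\ge(S_I-d)e_d$ gives $1=e_0(I;H)\le\dots\le e_{201}(I;H)$. Both claims follow for large $K_0$. ∎

**Lemma 2.2.** *Let $g$ be entire with $\sum_Iq_I(g)\ll n$, and let $\alpha\ge\delta^3$. Any collection of at most $\alpha n$ blocks contains $\lesssim\alpha n$ zeros $p$ of $g$ with $|\operatorname{Im}p|\le1/2$ and $|g'(p)|\ge\beta_1/4$. A single block $I$ contains $\lesssim\log(2+q_I(g))$ such zeros.*

*Proof.* Apply Jensen's formula to $g(s)/(s-p)$ on $|s-p|\le4$. It gives $O(\ell+\log(2+q_I(g)))$ zeros within distance $2$ of $p$. This proves the second claim. The first follows by concavity of the logarithm. ∎

The constant $\lambda$ enters through the next lemma, which is proved in Appendix A.

**Lemma 2.3.** *With probability at least $1-\exp(-\delta^{0.3}n)$, we have $|\gamma|^2\le4N$ and $Y_2=\lambda\tau+O(\tau/\ell)$.*

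### 2.2 Repairable vectors

Fix $c_0\in(0,1/3)$ with $\mathbf P(\xi_j\ge c_0)\ge c_0$ and $\mathbf P(\xi_j\le-c_0)\ge c_0$. Call an interval *clean* for $g$ if $|g|\ge\delta^{0.9997}$ on it. Call a block *good* for $g$ if $|g|\ge(1-2/\ell)\delta$ on it and it contains a clean interval of length $\ell^4$.

**Definition 2.4.** The vector $\xi$ is *repairable* if there is $v\in\mathbb R^N$ with the following properties.

1. We have $v_j=(1-\theta_j)\xi_j+\theta_jt_j+w_j$, where $\theta_j\in[0,1]$, $\sum\theta_j\le\delta^3n$, $|t_j|\le c_0$ and $|w_j|\le\delta^3$.
2. We have $\|f_v\|_\infty\le\ell\delta^{-20}$, and both end arcs are clean for $f_v$.
3. All but at most $\delta^{2.01}n$ blocks are good for $f_v$.

Theorem 1.2 follows from the next three statements.

**Proposition 2.5** (Upper bound). $\mathbf P(m_n>(1+3/\ell)\delta)\le\exp(-\lambda\tau+O(\tau/\ell))$.

**Proposition 2.6** (Many repairable vectors). $\mathbf P(\xi\text{ is repairable})\ge\exp(-\lambda\tau-O(\tau/\ell))$.

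**Proposition 2.7** (Repair). *We have*
$$\mathbf P\big((1-3/\ell)\delta\le|f_\xi|\le2\ell\delta^{-20}\text{ on }\mathbb R\big)\ge e^{-\delta^2n}\,\mathbf P(\xi\text{ is repairable}).$$

## 3. Correlations over linearly many arcs

### 3.1 The key estimate

**Definition 3.1.** Let $\beta\in\{\beta_0,\beta_1\}$. A measurable function $G(y,w)$, smooth in $w$, is *$\beta$-admissible* if it is supported in $\{|y|\le1/2,\ \beta/2\le|w|\le4D^2\}$ and
$$|\partial_w^\alpha G|\lesssim\beta^{-|\alpha|}\min\big(1,\delta^{0.999}/|yw|\big)\qquad(|\alpha|\le m).$$
It is *balanced* if in addition it is supported in $|y|\le\delta^{0.0005}\beta$ and $\int y^jG(y,w)\,dy=0$ for all $w$ and all $0\le j<m$. Its *mass* is $\iint|w|^2|G|\,dw\,dy$, which is $\lesssim\delta^{0.999}$.

The functions $H_i$ are $\beta_i$-admissible. The function $G_0$ is balanced for $\beta_0$, and $G_1$ and $\kappa_1-\kappa_2$ are balanced for $\beta_1$.

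Let $\mathcal J$ be the partition into blocks, or one of the three partitions obtained by grouping consecutive blocks in threes, with shorter groups allowed at the ends. We use two kinds of *terms* on an interval $J\in\mathcal J$. A *monomial* of degree $d$, where $1\le d\le603$, is a sum
$$\sum_{p_1,\dots,p_d\in J\text{ distinct}}\omega(\operatorname{Re}p_1,\dots,\operatorname{Re}p_d)\prod_{i=1}^dG^{(i)}(p_i),$$
with deterministic $|\omega|\le1$ and admissible $G^{(i)}$. If $J$ consists of three blocks and $I$ is the middle one, we also allow the *marker*
$$M_I=\frac{\beta_0}{\delta_1}\int_I\chi\Big(\frac{|f(x)|}{5\delta_1}\Big)\chi\Big(\frac{|f'(x)|}{4\beta_0}\Big)dx,\qquad\delta_1=\delta^{0.9995}.$$
It detects dips that are too slow to be seen by $b_0$.

**Definition 3.2.** The *size* of a marker is $\delta^{2.04}$. The size of a monomial is $\delta^{110}$ if $d>200$ or some $G^{(i)}$ is balanced. Otherwise it is $\delta^{1.9}+\operatorname{mass}(G^{(1)})$.

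A family $(g_J)_{J\in\mathcal J}$ *has size $\mu$* if each $g_J$ is a linear combination of $O(1)$ terms on $J$, all formed with the same $\beta$, and each coefficient $a$ satisfies $|a|\lesssim1$ and $|a|\cdot(\text{size of its term})\lesssim\mu$.

A *tilt* is a random variable
$$\mathcal T=\exp(\langle h,\xi\rangle+\langle h',\gamma\rangle+i\langle u_0,X\rangle),\qquad h,h',u_0\in\mathbb R^N,\quad|u_0|\le\ell^{100}.$$
We write $\|\mathcal T\|=\exp(C|h|^2+C|h'|^2)$, where $C$ is large. In particular $\mathbf E|\mathcal T|^2\le\|\mathcal T\|^2$. Put $k_0=\lfloor\delta^{0.99}n\rfloor$.

**Theorem 3.3.** *If $(g_J)$ has size $\mu\ge\delta^{101}$, then for every tilt $\mathcal T$ and every $1\le k\le k_0$,*
$$\sum_{\mathcal S\subset\mathcal J,\ |\mathcal S|=k}\Big|\mathbf E\,\mathcal T\prod_{J\in\mathcal S}g_J\Big|\le\delta^{ck}\exp(\delta^{-0.001}\mu n)\,\|\mathcal T\|.$$

The proof is given in Section 8.

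### 3.2 Summing the expansion

Let $U_J=\ell\sum_{d=1}^{603}e_d(J;H_0)$, with $\ell M_I$ added when $J$ has a marker. This family has size $\delta^{0.999}$. Every family used below satisfies $|g_J|\le U_J$.

Let $\mathcal G$ be the event that the conclusion of Lemma 2.3 holds and that $e_{k_0}((U_J))\le4^{-k_0}$ for each of the four partitions. Theorem 3.3 and Markov's inequality give
$$\mathbf P(\mathcal G^c)\le e^{-4k_0}.\tag{3.1}$$

**Corollary 3.4.** *If $(g_J)$ has size $\mu\ge\delta^{101}$ and $|g_J|\le U_J$, then*
$$\mathbf E\,\mathbf 1_{\mathcal G}\mathcal T\prod_J(1+g_J)=\sum_{k=0}^{k_0}\mathbf E\,\mathcal Te_k((g_J))+O\big(e^{-\delta^{0.995}n}\|\mathcal T\|\big).\tag{3.2}$$
*Consequently,*
$$\mathbf E\,\mathbf 1_{\mathcal G}\mathcal T\prod_J(1+g_J)=\mathbf E\mathcal T+O\big(\delta^ce^{\delta^{-0.001}\mu n}\|\mathcal T\|\big).\tag{3.3}$$

*Proof.* By Newton's inequalities, $e_k(U)^{1/k}$ is nonincreasing in $k$. So on $\mathcal G$ the terms with $k>k_0$ have total modulus at most $4^{-k_0}$.

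It remains to bound $\mathbf E\,\mathbf 1_{\mathcal G^c}|\mathcal T|e_k(U)$ for $k\le k_0$. For $k\ge k_0/\ell^2$ we drop the indicator and apply Theorem 3.3 to $(U_J)$. For smaller $k$, note that $U_J\le\delta^{-1}(1+n_J)^{603}$, where $n_J$ is the number of zeros in $J$. Since $\sum n_J\le2n$, we get
$$e_k(U)\le(n/\delta k)^{O(k)}\le e^{k_0}.$$
Now (3.1) and the Cauchy–Schwarz inequality give (3.2). Then (3.3) follows from Theorem 3.3. ∎

## 4. Proof of Proposition 2.5

In (2.1) take $z=1-\delta^3$, $H=H_1$, and $G$ equal to $G_1$ or $\pm\ell^3(\kappa_1-\kappa_2)$. The family $(W_I-1)$ has size $\delta^{101}$, so
$$\mathbf E\,\mathbf 1_{\mathcal G}\prod_IW_I\le\exp(\delta^{100}n+O(\delta^c)).\tag{4.1}$$
Since $1+zG\ge\delta^{3|G|}$, Lemma 2.1 gives $W_I\ge\delta^{O(1)}$ for every block.

Call a block *large* if $q_I(f)>\delta^{-1.4}$. On $\mathcal G$ there are $O(\delta^{1.4}n)$ large blocks. By Lemma 2.2 they contain $\lesssim\delta^{1.4}n$ zeros in the support of $G$. Every other block contains $\lesssim1$ such zeros, so it has $\Pi_I\le2$, and hence $W_I\ge\Pi_I$. Also $\sum_p(\kappa_1(p)^2+\kappa_2(p)^2)\ll\delta^{1.27}n$.

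For $G=\pm\ell^3(\kappa_1-\kappa_2)$ these facts give, on $\mathcal G$,
$$\log\prod_IW_I\ge\pm\ell^3(Y_1-Y_2)-\delta^{1.2}n.$$
Thus $\mathbf E\,\mathbf 1_{\mathcal G}\exp(\ell^3|Y_1-Y_2|)\le3e^\tau$. Since $Y_2\le2\tau$ on $\mathcal G$, it follows that
$$\mathbf E\big[\mathbf 1_{\mathcal G}(1+e^{Y_1})\mathbf 1_{|Y_1-Y_2|>\tau/\ell}\big]\le e^{-\ell\tau}.\tag{4.2}$$

Now take $G=G_1$, and suppose that $\min_{\mathbb R}|f|>(1+2/\ell)\delta$. A zero $p$ with $b_1(p)\ne0$ has $|\operatorname{Im}p|\le2\delta^{0.998}$. If its block were not large, Taylor's formula would give
$$|f(\operatorname{Re}p)|\le(1+1/\ell)\delta+O(\delta^{1.29}),$$
which is impossible. Hence $\log\prod W_I\ge Y_1-\delta^{1.2}n$ on $\mathcal G$. By (3.1), (4.1), (4.2) and Markov's inequality,
$$\mathbf P\big(\min_{\mathbb R}|f|>(1+2/\ell)\delta\big)\le\exp(-\lambda\tau+O(\tau/\ell)).$$

Šidák's inequality [Sid] says that the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. With (1.2), it gives $\mathbf P(\|f_\gamma\|_\infty\le D)\ge\exp(-\delta^{10}n)$. The proposition follows because $\gamma$ is independent of $\xi$ and $\sigma D\le\delta/\ell$. ∎

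## 5. Proof of Proposition 2.6

### 5.1 A weighted measure

Take $G=G_0$ and $H=H_0$ in (2.1), and let $Z(z)=\mathbf E\,\mathbf 1_{\mathcal G}\prod_IW_I(z)$. We claim that some $z_*\in[1-\delta^3,1]$ satisfies
$$Z(z_*)\ge\exp(-\delta^{99}n-O(\delta^c)).\tag{5.1}$$
If $\delta^{100}n<1$, this is immediate from (3.3).

Otherwise consider the polynomial
$$\tilde Z(z)=\sum_{k\le k_0}\mathbf E\,e_k((W_I(z)-1)_I).$$
It satisfies $\tilde Z(0)\ge1$, and Theorem 3.3 gives $|\tilde Z|\le2\exp(\delta^{100}n)$ on $|z|\le2$. In this disc slit along $[1-\delta^3,1]$, the slit has harmonic measure $\gg1/\ell$ as seen from $0$. Since $\log|\tilde Z|$ is subharmonic,
$$\max_{[1-\delta^3,1]}|\tilde Z|\ge\exp(-C\ell\delta^{100}n).$$
Now (5.1) follows from (3.2), because $Z\ge0$ on $[0,1]$ by Lemma 2.1.

Fix $z=z_*$ and define the probability measure
$$d\mathbf Q=Z^{-1}\mathbf 1_{\mathcal G}\prod_IW_I\,d\mathbf P.$$
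It suffices to show that, with $\mathbf Q$-probability $1-O(1/\ell)$,
$$\xi\text{ is repairable}\quad\text{and}\quad\prod_IW_I\le\exp(\lambda\tau+O(\tau/\ell)).\tag{5.2}$$
Indeed, (5.1) then gives the required lower bound on the $\mathbf P$-probability of this event. In the rest of this section, *likely* means having $\mathbf Q$-probability $1-O(1/\ell)$.

### 5.2 Exceptional blocks

Write $W_J=\prod_{I\subset J}W_I$. Suppose that $W'_J\ge W_J$, and that $(W_J'-1)$ satisfies the hypotheses of Corollary 3.4 with $\mu\ge\delta^{90}$. Then (3.3), (5.1) and Jensen's inequality give
$$\mathbf E_{\mathbf Q}\sum_J\log(W'_J/W_J)\ll\delta^{-0.001}\mu n+\delta^c.\tag{5.3}$$

Put $R_I=(K_0E_I+\delta^2S_I)/W_I$. Call $I$ *regular* if $R_I\le c_1$, where $c_1$ is a small constant. By Lemma 2.1, a regular block has
$$S_I\le401,\qquad W_I\le\Pi_I/(1-2R_I)\ll1.$$
For small $c_1$ it follows that $E_I<2^{-201}$, so at most $200$ zeros in $I$ have $H_0(p)\ge1/2$. Moreover no zero in $I$ has $b_0(p)=1$, since that would give $W_I\ll\delta^3$ and $S_I\ge1/2$.

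We apply (5.3) three times.

- Taking $W'_I=W_I(1+R_I)$ and $\mu=\delta^{2.999}$, the expectation of $\sum_I\min(R_I,1)$ is $O(\delta^{2.9}n+\delta^c)$.
- Taking $W'_J=W_J+M_I$ on triples and $\mu=\delta^{2.04}$, the expected number of triples of regular blocks with $M_I\ge1$ is $O(\delta^{2.03}n+\delta^c)$.
- Let $H^\flat=H_0\,\chi(|w|/2\beta_1)$. Then $|\kappa_0-\kappa_1|\le H^\flat$ and $\operatorname{mass}(H^\flat)\lesssim\delta^{1.005}$. Taking $W_I'=W_I+e_1(I;H^\flat)$, the sum of $e_1(I;H^\flat)$ over regular blocks has expectation $O(\delta^{1.004}n+\delta^c)$.

Next we control large values. By (3.3) and (5.1), $\mathbf E_{\mathbf Q}\mathcal T\le A_0\|\mathcal T\|$ for every real tilt, where $A_0=\exp(2\delta^{99}n+O(\delta^c))$. Put $\bar q_I=q_I(f_\xi)+q_I(f_\gamma)$, where $I$ is a block or one of the two intervals $[0,D]$, $[\pi n-D,\pi n]$.

The exponential of a nonnegative quadratic form is an average of real tilts over a Gaussian choice of $(h,h')$. So by (1.3), for any set $\mathcal S$ of such intervals,
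$$\mathbf E_{\mathbf Q}\exp\Big(c\sum_{I\in\mathcal S}\bar q_I\Big)\le A_0e^{CD|\mathcal S|}.$$
Thus $\mathbf Q(\bar q_I>D^2\text{ for all }I\in\mathcal S)\le A_0e^{-D|\mathcal S|}$. Let $N_*$ be the number of $I$ with $\bar q_I>D^2$. Summing over $\mathcal S$ gives $\mathbf E_{\mathbf Q}2^{N_*}\le A_0(1+e^{-D})^n$, and hence
$$\mathbf E_{\mathbf Q}N_*\ll\delta^{99}n+\delta^c.\tag{5.4}$$

Call a block *exceptional* if it or a neighbor is irregular, if it has a marker $M_I\ge1$, or if $\bar q_I>D^2$. The expected number of exceptional blocks is $O(\delta^{2.03}n+\delta^c)$. This number is an integer, so by Markov's inequality it is likely to be at most $\delta^{2.02}n$, even when $\delta^{2.02}n<1$.

We can now prove the second half of (5.2). On a regular block,
$$\log W_I\le\sum_{p\in I}\big(\kappa_1(p)+H^\flat(p)+\delta^3\big)+4R_I.$$
On any block, $W_I\ll(1+n_I)^{201}$. So if there are at most $\delta^{2.02}n$ irregular blocks, their contribution to $\sum\log W_I$ is at most $\delta^2n$, by concavity. By Lemma 2.2 their contribution to $Y_1$ has modulus at most $\delta^2n$. It is therefore likely that $\prod W_I\le\exp(Y_1+O(\tau/\ell))$. By (4.2) and (5.1), the part of this event on which $Y_1>Y_2+\tau/\ell$ has $\mathbf Q$-probability $O(1/\ell)$. Since $Y_2=\lambda\tau+O(\tau/\ell)$ on $\mathcal G$, the bound in (5.2) is likely.

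Now let $I$ be a non-exceptional block other than the first and the last. Near $I$ we have $f',f''\ll D$ and $f-f_\xi\ll\sigma D$. Suppose that $x\in I$ and $|f(x)|\le\delta_1$. Then $|f'(x)|>3\beta_0$, since otherwise the integrand of $M_I$ would equal $1$ on an interval of length $\delta_1/\beta_0$. As $D\delta_1/\beta_0^2\le\delta^{0.29}$, Rouché's theorem gives a zero $p$ with
$$|p-x|\le\delta^{0.6},\qquad2\beta_0\le|f'(p)|\le D^2,\qquad|\operatorname{Im}p|\,|f'(p)|\le(1+\delta^{0.1})|f(x)|.$$
This zero lies in $I$ or a neighboring block and has $H_0(p)\ge1/2$. There are at most $600$ such zeros, and none has $b_0(p)=1$. We conclude that
$$|f_\xi|\ge(1-1/\ell)\delta\ \text{ on }I,\qquad|f_\xi|\ge\delta_1/2\ \text{ on a subinterval of length }\ell^4.\tag{5.5}$$

It remains to arrange condition 2 of Definition 2.4. Once the end arcs are clean, the first and last blocks are good as well.

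### 5.3 The case $n\le\delta^{-90}$

By (5.4) it is likely that $N_*=0$, so that $f_\xi,f_\gamma,f'\ll D$ on $\mathbb R$. We take $v=\xi$, and need only check the end arcs.

By (3.3), $\mathbf E_{\mathbf Q}e^{it\cdot f(x)}=\mathbf Ee^{it\cdot f(x)}+O(\delta^c)$ for $|t|\le\ell^{100}$. For $0\le x\le4D$, the last expectation has modulus at most
$$\exp\big(-c(\operatorname{Re}t)^2-c\min(1,x^2)(\operatorname{Im}t)^2\big).$$
Esseen's concentration inequality, in dimensions one and two, gives
$$\mathbf Q(|f(0)|\le1/\ell)\ll1/\ell,\qquad\mathbf Q(|f(x)|\le\ell^{-24})\ll\ell^{-41}\quad(\ell^{-7}\le x\le4D).$$
Take a union bound over a net of spacing $\ell^{-30}$ and use the bound on $f'$. It is likely that $|f|\ge\ell^{-25}$ on $[0,4D]$. The same argument applies at $\pi n$, so both end arcs are clean for $f_\xi$.

### 5.4 The case $n>\delta^{-90}$

Apply the bounded Lipschitz function $\psi(t)=t\chi(|t|)$ to vectors coordinatewise. It is likely that
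$$\Big\langle\psi\Big(\sum_ia_ir_i\Big),\xi\Big\rangle\le c_0\delta^8n\qquad\text{whenever }\sum_i|a_i|\le C\delta^{20}n.\tag{5.6}$$
To see this, round each $a_i$ towards zero to an integer. By (1.2) the left side changes by $O(\delta^{10}n)$. There are at most $\exp(\delta^{19}n)$ integer vectors to consider. For each of them, the bound on real tilts shows that the left side exceeds $c_0\delta^8n/2$ with $\mathbf Q$-probability at most $A_0\exp(-c\delta^{16}n)$.

Let $\mathcal V$ be the compact convex set of vectors $((1-\theta_j)\xi_j+\theta_jt_j)_j$ with $\theta_j\in[0,1]$, $\sum\theta_j\le\delta^8n$ and $|t_j|\le c_0$. We claim that, under (5.6), some $v\in\mathcal V$ has $\max_i|\langle r_i,v\rangle|\le\delta^{-20}$.

If not, separation gives $u=\sum a_ir_i$ such that $\langle u,v\rangle>\delta^{-20}\sum|a_i|$ for all $v\in\mathcal V$. The vector $u$ has more than $\delta^8n$ nonzero entries, since otherwise some $v\in\mathcal V$ would vanish on its support. We may therefore rescale $u$ so that $\theta_j=1-\chi(|u_j|)$ satisfies $\sum\theta_j=\delta^8n$. With $t_j=-c_0\operatorname{sgn}u_j$ we obtain
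$$\delta^{-20}\sum_i|a_i|<\langle\psi(u),\xi\rangle-c_0\delta^8n.$$
This forces $\sum|a_i|\le C\delta^{20}n$, and then it contradicts (5.6). The claim follows.

The resulting $v$ has $\|f_v\|_\infty\ll\delta^{-20}$ and $|v-\xi|^2\ll\delta^8n$. By (1.3), $f_v-f_\xi\ll\delta^2$ on all but $O(\delta^4n)$ blocks.

To clean the end arcs we add bumps. Let $\check\varpi$ be the inverse Fourier transform of $\varpi$, with $\int\check\varpi=1$. For $\alpha\in\mathbb C$ and an interval $\Omega\subset[0,\pi n]$ of length $O(D)$, let $\phi_{\Omega,\alpha}$ be the $2\pi n$-periodization of $(\alpha\mathbf 1_\Omega+\bar\alpha\mathbf 1_{-\Omega})*\check\varpi$. Then
$$\phi_{\Omega,\alpha}=f_w\quad\text{for a real vector }w\text{ with }|w|_\infty\ll|\alpha|D/\sqrt n.\tag{5.7}$$
On $[0,\pi n]$, the bump differs from $\alpha\mathbf 1_\Omega$ by $O(|\alpha|e^{-c\sqrt r})$ at distance $r$ from $\partial\Omega$. For real $\alpha$, the points $0$ and $\pi n$ need not be counted in $\partial\Omega$.

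Add to $f_v$ the bumps with $\alpha=C\delta^{-20}$ on $[0,5D]$ and $[\pi n-5D,\pi n]$. Their coefficients are at most $\delta^3$ in total. They make the end arcs clean and spoil only $O(1)$ other blocks. Together with (5.5), this shows that $\xi$ is repairable. ∎

## 6. Proof of Proposition 2.7 and Theorem 1.2 (main result)

We use Spencer's theorem [Spe] in its rectangular form: for an $M\times s$ matrix $A$ with entries in $[-1,1]$ and $s\le M$, there is $\epsilon\in\{\pm1\}^s$ with $|A\epsilon|_\infty\ll\sqrt{s\log(2M/s)}$.

**Lemma 6.1.** *Let $g=f_u$ with $\|g\|_\infty\le\delta^{-21}$, let $\Omega$ be an interval of length $O(D)$, and let $a\ge\delta$. The set of $\alpha$ with $\min_\Omega|g+\alpha|\le a$ occupies a proportion $O(1/\ell)$ of the disc $|\alpha|\le\ell^6a$.*

*Proof.* By Bernstein's inequality, $g$ is within $\delta$ on $\Omega$ of a Taylor polynomial of degree $O(D)$. Split $\Omega$ into $O(D)$ intervals on which the real and imaginary parts of this polynomial are monotone. The image of each meets $O(\ell^6)$ squares of the grid of side $a$ within distance $O(\ell^6a)$ of the origin. So the set in question has area $O(D\ell^6a^2)$. ∎

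*Proof of Proposition 2.7.* Let $v$ be as in Definition 2.4.

**Step 1: removing the remaining dips.** In each good block choose a cut point, at the center of a clean interval of length $\ell^4$. Consider the intervals between consecutive cut points that contain a block which is not good. Split each into an odd number of pieces of length between $D$ and $3D$, numbered from the left. There are $O(\delta^{2.01}n)$ pieces in all.

For each even-numbered piece, Lemma 6.1 gives $|\alpha|\le\ell^{13}\delta$ such that $|f_v\pm\alpha|\ge\ell^7\delta$ on its $4\ell^3$-neighborhood. Attach to the piece the bump $\phi_{\Omega,\alpha}$, where $\Omega$ is its $5\ell^3$-neighborhood.

For each odd-numbered piece, let $\phi',\phi''$ be the bumps of its even neighbors, or zero if these are absent. Lemma 6.1 gives $|\alpha|\le2\ell^6\delta$ such that $|f_v\pm\phi'\pm\phi''\pm\alpha|\ge2\delta$ on the piece, for all eight choices of signs. Attach the bump $\phi_{\Omega,\alpha}$, where $\Omega$ is its $\ell^3$-neighborhood.

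Add all these bumps to $f_v$, with arbitrary signs. The tails of the bumps beyond distance $\ell^3$ sum to less than $\delta^2$. On even pieces, and within $2\ell^3$ of a cut point, the odd bumps are too small to bring the modulus below $\delta$. On the rest of the odd pieces the modulus is at least $2\delta-\delta^2$. Elsewhere it is at least $(1-2/\ell)\delta-\delta^2$.

By (5.7) and Spencer's theorem, the signs can be chosen so that the sum of the bumps is $f_{w'}$ with $|w'|_\infty\lesssim\delta^{2.005}$.

**Step 2: rounding.** Realize $\xi_j$ as follows. Sample $a_j^+\ge c_0$, $a_j^-\le-c_0$ and $a_j^0$ from suitable laws, and then select one of the three with probabilities $c_0,c_0,1-2c_0$. We condition on all the $a$'s, so that only the selectors are random.

Put $\rho=\delta^{2.004}$ and $v'=(1-\rho)(v+w')$. Since $|w+w'|_\infty\le c_0\rho$, we can write
$$v_j'=(1-\theta'_j)\xi_j+\theta'_jt'_j,\qquad\theta_j'=\rho+(1-\rho)\theta_j,\quad|t_j'|\le c_0.$$
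Hence $v'_j=\xi_j+\theta_j''(a_j-\xi_j)$, where $a_j\in\{a_j^+,a_j^-\}$, $0\le\theta''_j\le\theta'_j$ and $\sum\theta''_j\le4\rho n$.

We round $\theta''$ to a vector in $\{0,1\}^N$ one binary digit at a time, as in [LSV]. First round down to dyadic rationals, with negligible error. When the last digit is in place $l$, at most $2^{l+2}\rho n$ coordinates have that digit equal to $1$. Add $\pm2^{-l}$ to these coordinates, using Spencer's signs for the matrix with entries $r_{ij}(a_j-\xi_j)$. Reverse all the signs if necessary, so that $\sum\theta''_j$ does not increase. By (1.2), the total change in the polynomial is
$$\ll\sum_{l\ge1}2^{-l}\sqrt{2^l\rho\ell}\ll\sqrt{\rho\ell}=o(\delta/\ell).$$

So every repairable outcome can be turned into an outcome in the desired event by changing at most $4\rho n$ selectors. The ratio of the two probabilities is therefore at most
$$\sum_{j\le4\rho n}\binom Nj(2/c_0)^j\le e^{\delta^2n}.\qquad∎$$

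*Proof of Theorem 1.2.* Let $\tau$ be as in the theorem. For the upper bound, apply Proposition 2.5 with $\delta=(\tau/n)(1-4/\log(n/\tau))$. For the lower bound, apply Propositions 2.6 and 2.7 with $\delta=(\tau/n)(1+4/\log(n/\tau))$. ∎

## 7. Sparse trigonometric sums near a lattice

### 7.1 Packets and divided differences

A *packet of amplitude $R$ at $x$* is a vector in $\mathbb C^N$ with entries
$$N^{-1/2}\sum_\pm a_\pm(j/n)e^{\pm ijx/n},\qquad\|a_\pm\|_{C^4[-1,1]}\le R.$$
For packets $u_C$ of amplitudes $R_C$ at $1$-separated points of $[0,\pi n]$,
$$\Big|\sum_Cu_C\Big|^2\ll\sum_CR_C^2.\tag{7.1}$$
To prove this, extend each $a_\pm$ to a $4$-periodic function, whose $r$th Fourier coefficient is $O(R_C(1+|r|)^{-4})$. Then apply the large sieve inequality separately for each $r$. The same argument works with $C^2$ norms, and on any interval of indices after rescaling.

Let $\mathbf s=(s_1,\dots,s_M)$ be a list of $O(1)$ nodes, possibly repeated, with $|\operatorname{Im}s_i|\le1/2$. Assume that their real parts span an interval $I_{\mathbf s}\subset[D,\pi n-D]$ of length $O(\ell^4)$. Using divided differences, put
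$$\Lambda_{\mathbf s}(v)=(f_v[s_1],f_v[s_1,s_2],\dots,f_v[s_1,\dots,s_M]).$$
For $t\in\mathbb C^M$, define $u_{\mathbf s}(t)\in\mathbb R^N$ by $\langle u_{\mathbf s}(t),v\rangle=t\cdot\Lambda_{\mathbf s}(v)$.

**Lemma 7.1.** *Let $u=u_{\mathbf s}(t)$.*

*(a) The vector $u$ is a packet of amplitude $\lesssim|t|$ at $\operatorname{Re}s_1$.*

*(b) If $x\in[0,\pi n]$ and $|y|\le10$, then $|f_{\varpi u}(x+iy)|\ll|t|\exp(-c\operatorname{dist}(x,I_{\mathbf s})^{1/2})$.*

*(c) We have $|t|\lesssim\|f_{\varpi u}\|_{L^2(\mathcal N)}$, where $\mathcal N$ is the $1/2$-neighborhood of the convex hull of the nodes.*

*Proof.* We have $u_j=N^{-1/2}\operatorname{Re}\alpha(j/n)$ with $\alpha=\sum_r\bar t_r\alpha_r$, where $\alpha_r(\theta)$ is the divided difference of $s\mapsto e^{i\theta s}$ at $s_1,\dots,s_r$. By the Hermite–Genocchi formula, $\alpha_r(\theta)$ is $(i\theta)^{r-1}/(r-1)!$ times an average of $e^{i\theta s}$ over the convex hull. This gives (a), and (b) follows by Poisson summation.

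For (c), consider $e^{-i\theta\operatorname{Re}s_1}\alpha(\theta)$. Its derivatives of bounded order are $\lesssim|t|$. Its first $M$ Taylor coefficients at $0$ are obtained from $\bar t$ by a triangular matrix with entries $\lesssim1$ and diagonal entries $i^{r-1}/(r-1)!$. By Taylor's formula, $|\alpha|\gtrsim|t|$ at some point near $0$, and hence on an interval of length $\gtrsim1$.

Now $2(\operatorname{Re}\alpha)^2=|\alpha|^2+\operatorname{Re}\alpha^2$. The frequencies of $\alpha^2$ are at distance at least $D$ from $2\pi n\mathbb Z$, so its contribution against $\varpi$ is negligible. Thus
$$|t|^2\lesssim\sum_j\varpi(j/n)u_j^2=t\cdot\Lambda_{\mathbf s}(\varpi u)\ll|t|\,\|f_{\varpi u}\|_{L^2(\mathcal N)},$$
where the last step uses Cauchy's estimates. ∎

### 7.2 The covering lemma

Put $\eta=\delta^{0.989}$.

**Lemma 7.2.** *Let $\delta^{300}n\le k\le k_0$ and $a\asymp1$. There is a discrete measure $\mathfrak p$ on $\mathbb R^N$, of total mass at most $1$, with the following property. Let $u$ be a sum of $O(k)$ real packets, of amplitudes $R_C\ge1$, at $1$-separated points $x_C\in[0,\pi n]$. Suppose that*
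$$\sum_CR_C^2\lesssim k\sigma^{-2},\qquad\sum_j\|au_j\|_{\mathbb R/\mathbb Z}^2\lesssim k.$$
*Then there is $\hat u$ with*
$$|\varpi(u-\hat u)|^2\lesssim k,\qquad\mathfrak p(\hat u)\ge\ell^{-O(k)}\prod_C(1+\sqrt\eta R_C)^{-3}.$$

*Proof.* By rescaling we may take $a=1$. We describe $\hat u$ by a sequence of choices, and $\mathfrak p$ is obtained by making each choice uniformly at random. Let $L_0=\lceil\ell^{C_1}k\rceil$ and $L=\lceil\ell^3\rceil L_0$, where $C_1$ is a large constant. Then $\eta'=L/n\le\eta$.

**Step 1: the initial window.** Write $j=-n+L\theta$ with $0\le\theta<1$. Let $A_C\asymp1+\sqrt{\eta'}R_C$ be a power of two, and write
$$\eta'x_C=m_C+\varphi_C+\epsilon_C,\qquad m_C\in\mathbb Z,\quad\varphi_C\in A_C^{-1}\mathbb Z\cap[0,1),\quad0\le\epsilon_C<1/A_C.$$
List the packets from left to right. The nondecreasing sequence $(m_C)$ takes values in $[0,\pi L]$, so it has $\ell^{O(k)}$ possibilities. So does $(A_C)$, since $\sum\log A_C\ll k\ell$.

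On the window, the packet at $x_C$ equals $L^{-1/2}\operatorname{Re}(B_C(\theta)e^{i(m_C+\varphi_C)\theta})$. Here $B_C\ll A_C$, and the derivatives of $B_C$ of orders $1$ to $4$ are $O(1+\eta^{3/2}R_C)$. Let $B_C^*$ be a Gaussian integer nearest to $B_C(0)$. The pair $(\varphi_C,B_C^*)$ has $O(A_C^3)$ possibilities.

For each integer $r$ that occurs among the $m_C$, the remainder
$$\sum_{C:\,m_C=r}(B_C(\theta)-B_C^*)e^{i\varphi_C\theta}$$
has $C^4$ norm $O(k_r)$, where $k_r=\lceil\sum_{m_C=r}(1+\eta^{3/2}R_C)\rceil$. By Cauchy–Schwarz, $\sum k_r\ll k$. A ball of radius $R\ge1$ in $C^4[0,1]$ can be covered by $e^{O(R)}$ unit balls of $C^2[0,1]$. So all the remainders can be specified, each to within $1$ in $C^2$, with $e^{O(k)}$ choices.

By the rescaled form of (7.1), these data determine a vector $\tilde u$ on the window with $|\tilde u-u|^2\ll k$ there.

**Step 2: a predictor.** Take the union of the arcs of radius $C/L_0$ about the points $\pm m_C/L$ in $\mathbb R/2\pi\mathbb Z$. Let $V$ be its indicator function convolved with the Fejér kernel of order $L_0$. Then $0\le V\le1$, the mean of $V$ is $V_0\ll k/L_0$, and $V\ge1/2$ within $1/L_0$ of each point $\pm m_C/L$.

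Let $V_+$ be the real polynomial with $V_+(0)=0$ and $\operatorname{Re}V_+(e^{i\theta})=V(\theta)-V_0$. Put
$$\Gamma_\infty=\exp(-\ell^2V_+)=\sum_{l\ge0}g_lz^l.$$
On the unit circle, $|\Gamma_\infty|\le e^{\ell^2V_0}\le2$, and $|\Gamma_\infty|\le2e^{-\ell^2/2}$ where $V\ge1/2$. Since $g_0=1$, Parseval's identity gives $\sum_{l\ge1}g_l^2\ll\ell^2k/L_0$.

Let $\varrho=e^{1/L_0}$. The multiplier $\varrho^{|l|}$ is uniformly bounded in the supremum norm on trigonometric polynomials of degree $L_0$. So $|\Gamma_\infty|\le e^{C\ell^2}$ on $|z|=\varrho$. For $|z|=1$, the difference
$$\Gamma_\infty(z)-\sum_{l<L}g_l(1-\varrho^{-2(L-l)})z^l$$
equals $\varrho^{-L}z^L$ times the Poisson integral, at radius $1/\varrho$, of $z^{-L}\Gamma_\infty(\varrho z)$. (This approximation is due to Babenko [Bab].) It is therefore at most $e^{-\ell^2}$ in modulus.

Resetting the constant term to $1$, we obtain a real polynomial $\Gamma=1+\sum_{1\le l<L}\Gamma_lz^l$, determined by $(m_C)$. It satisfies
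$$|\Gamma|\le3\text{ on }|z|=1,\qquad\sum_{l\ge1}\Gamma_l^2\ll\ell^{2-C_1},\tag{7.2}$$
and $|\Gamma|\le\delta^{10}$ where $V\ge1/2$.

Expand the packets into Fourier modes as in the proof of (7.1). Modes with $|r|\le1/\eta'$ have frequencies at which $V\ge1/2$. The other modes have total coefficient $O(\eta^3R_C)$. Hence
$$\sum_{j=-n+L}^n(\Gamma*u)_j^2\ll\eta^6\sum_CR_C^2\le k.\tag{7.3}$$

**Step 3: tracking.** Let $[\cdot]$ denote a nearest integer, and put $\varepsilon_j=u_j-[u_j]$. Fix $B\ge1$, with $B\lesssim1$, such that the hypothesis gives $|\varepsilon|^2\le Bk$. Let $R=B\ell$, and let $\zeta_j$ be independent Bernoulli variables of mean $1/R$. Set $y_j=\tilde u_j$ on the window. For later $j$ define recursively
$$\hat u_j=-\sum_{l\ge1}\Gamma_ly_{j-l},\qquad d_j=[u_j]-[\hat u_j],\qquad y_j=[\hat u_j]+R\zeta_jd_j.$$
Then
$$y_j-u_j=-\varepsilon_j+(R\zeta_j-1)d_j,\qquad\hat u_j-u_j=-\sum_{l\ge1}\Gamma_l(y-u)_{j-l}-(\Gamma*u)_j.$$
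The variables $(R\zeta_j-1)d_j$ are martingale differences with second moments at most $R\,\mathbf Ed_j^2$. We use orthogonality for these, and the supremum bound on $\Gamma$ for the other errors. With $|\hat u-u|$ taken over $j\ge-n+L$, (7.2) and (7.3) give
$$\mathbf E|\hat u-u|^2\ll Bk+R\ell^{2-C_1}\,\mathbf E\sum_jd_j^2.$$
Since $d_j$ is an integer, $|d_j|\le2|[u_j]-\hat u_j|\le2|\varepsilon_j|+2|\hat u_j-u_j|$. For large $C_1$ the last term can be absorbed. We obtain
$$\mathbf E|\hat u-u|^2\ll Bk,\qquad\mathbf E\sum_j\zeta_j|d_j|\le R^{-1}\,\mathbf E\sum_jd_j^2\ll k/\ell.$$

Some outcome satisfies both bounds, with larger constants. The vector $\hat u$, extended by zero on the window, is determined by $\tilde u$, $\Gamma$ and the integer sequence $(\zeta_jd_j)$. That sequence has $\ell^1$ norm $O(k/\ell)$, so it has $e^{O(k)}$ possibilities, because $\log(n/k)\ll\ell$. Finally, $\varpi$ vanishes on the window. Multiplying the numbers of choices proves the lemma. ∎

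## 8. Proof of Theorem 3.3

### 8.1 Fourier representation

Fix $\mathcal S$ and one term of $g_J$ for each $J\in\mathcal S$. Conditionally on $\xi$, the field $f$ is Gaussian. By Hermite interpolation, its values and first derivatives at $O(k_0)$ distinct points with real parts in $(0,\pi n)$ have a joint density. So by the Kac–Rice formula [AW, Chapter 6], inside the expectation we may replace each sum over distinct zeros by an integral against
$$\prod_i\delta_0(f(s_i))\,|f'(s_i)|^2\,dx_i\,dy_i,\qquad s_i=x_i+iy_i,$$
where $\delta_0$ is the Dirac mass on $\mathbb C$. A marker is already an integral over one real point.

Fix all the real parts, and split them into *clusters* at the gaps longer than $\ell^4$. Each $J$ has length at least $\ell^5$ and carries at most $603$ points. So a cluster meets at most two intervals $J$, which are adjacent. It has $d\le1206$ points and diameter $O(\ell^4)$. A marker is a cluster by itself.

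Consider a cluster $C$ of zeros $s_1,\dots,s_d$, with test functions $G^{(i)}$. We pass to divided differences, a device used for Gaussian zeros in [NS]. Take the nodes $\mathbf s=(s_1,\dots,s_d,s_1,\dots,s_d)$, and write $u_C=u_{\mathbf s}$ and $\Lambda_{\mathbf s}(X)=(A,B)\in\mathbb C^d\times\mathbb C^d$. Put
$$\varphi_i=f[s_1,\dots,s_d,s_i]=\sum_{r\le i}B_r\prod_{l<r}(s_i-s_l),\qquad w_i=\varphi_i\prod_{l\ne i}(s_i-s_l).$$
When $A=0$ we have $w_i=f'(s_i)$. The map $A\mapsto(f(s_i))_i$ has real Jacobian $\prod_{i<l}|s_i-s_l|^2$. So the integrand belonging to $C$ is $\delta_0(A)\Psi(\mathbf s,B)e^{\epsilon^2|B|^2/2}$, where
$$\Psi(\mathbf s,B)=e^{-\epsilon^2|B|^2/2}\prod_{i<l}|s_i-s_l|^2\prod_i|\varphi_i|^2G^{(i)}(y_i,w_i).$$
Here $\epsilon=\ell^{-C_2}$, with $C_2$ large.

Let $\hat\Psi$ be the Fourier transform of $\Psi$ in $B$, and let $g$ be a standard Gaussian vector in $\mathbb R^{2d}=\mathbb C^d$. Up to a constant, the factor belonging to $C$ is
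$$\mathbf E_g\iint\hat\Psi(\mathbf s,t'')\exp\big(\langle iu_C(t)+h_C,X\rangle\big)\,dt\,dy,\qquad t=(t',t'')\in\mathbb C^d\times\mathbb C^d.\tag{8.1}$$
The vector $h_C=\epsilon u_C(0,g)$ is a packet of amplitude at most $(1+|g|)/\ell$. A marker has a representation of the same kind, with nodes $(x,x)$, with $h_C=0$, and with $\hat\Psi$ replaced by the Fourier transform of its integrand. The inversions are justified by the Gaussian decay in (8.4) and (8.5) below.

Let $\mathfrak m_C$ be the integral of $\sup_t|\hat\Psi|$ over all positions of the points of $C$ in their prescribed intervals. Then
$$\mathfrak m_C\lesssim\begin{cases}\operatorname{mass}(G^{(1)})&d=1,\\ \delta^{1.998}&d=2,\\ \delta^{0.649d}&d\ge3,\\ \delta^{2.04}&\text{for a marker.}\end{cases}\tag{8.2}$$
In each case we bound the Fourier transform by the $L^1$ norm. For a marker this norm is $O(\delta_1\beta_0^3)$. For $d\ge3$ we use $\int\sup_w|G|\,dy\lesssim\delta^{0.999}/\beta_0$. For $d=2$ we use the identity $|s_1-s_2|^2|\varphi_1\varphi_2|=|w_1w_2|$ together with $\int\sup_w|wG|\,dy\lesssim\delta^{0.999}$.

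### 8.2 Cancellation at low frequencies

Suppose that some $G^{(i)}$ in the cluster is balanced. Put $t_*=\delta^{-0.0001}$, and consider the part of (8.1) with $|t|\le t_*$. The variable $y_i$ enters in two ways: through the node $s_i$, and as the first argument of $G^{(i)}$. Write the integrand as $\Xi(y_i,y_i)$, where the first slot refers to the node.

The derivative $\partial_1^j\Xi(0,y)$ is an integral over $B$ of a linear combination of functions $\partial_w^\alpha G^{(i)}(y,w)$. Neither $w$ nor the coefficients depend on $y$. Hence $\int y^j\partial_1^j\Xi(0,y)\,dy=0$ for $j<m$, and Taylor's formula gives
$$\int\Xi(y,y)\,dy=\int\!\!\int_0^1y^m\,\partial_1^m\Xi(\theta y,y)\frac{(1-\theta)^{m-1}}{(m-1)!}\,d\theta\,dy.$$
Each derivative falling on $\hat\Psi$ costs $\lesssim1/\beta$. The exponential factor is an entire function of the first slot, and we express its derivatives by Cauchy's formula on a circle of radius $t_*^{-2}$. This costs $O(t_*^2)$ per derivative. It also changes the vector in the exponent by a complex packet of amplitude $\lesssim t_*^{-2}(t_*+|g|)$, which we absorb into $h_C$.

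Since $|y|\le\delta^{0.0005}\beta$, the low-frequency part becomes a superposition of exponentials of the same form as in (8.1), of total mass
$$\lesssim t_*^{4d}(\delta^{0.0005}t_*^2)^m\le\delta^{1000}.\tag{8.3}$$

We make this replacement in every cluster with a balanced function. Let $\nu_C$ be the resulting total variation measure on all parameters of $C$ other than $g$, including the real parts.

### 8.3 The characteristic function

Write $u=\sum_Cu_C(t_C)$. Let $\|\cdot\|_C$ be the $L^2$ norm on the $3$-neighborhood in $\mathbb C$ of the real interval spanned by $C$. Clusters are more than $\ell^4$ apart, so Lemma 7.1(b) and Schur's test give the first bound in
$$\sum_C\|f_{\varpi(u-u_C(t_C))}\|_C^2\le\delta^{10}\sum_C|t_C|^2,\qquad\sum_C|t_C|^2\lesssim|u|^2.\tag{8.4}$$
The second bound follows from the first, Lemma 7.1(c) and Parseval's identity.

For real $s,t$, and an independent copy $\xi_0'$ of $\xi_0$,
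$$|\mathbf Ee^{(s+it)\xi_0}|^2=\mathbf E\,e^{s(\xi_0+\xi_0')}\cos(t(\xi_0-\xi_0')).$$
Let $a$ have the law of $|\xi_0-\xi_0'|/2\pi$ conditioned on $|\xi_0-\xi'_0|\ge c_0$, so that $a\asymp1$. The identity gives
$$|\mathbf Ee^{(s+it)\xi_0}|\le\exp\big(Cs^2-c\,\mathbf E_a\|at\|^2_{\mathbb R/\mathbb Z}\big)$$
for $|s|\le1$. For $|s|>1$ the same bound is trivial if $C$ is large. Multiply over the coordinates, use Jensen's inequality in $a$, and integrate out $\gamma$. For every $\tilde h\in\mathbb C^N$ we obtain
$$|\mathbf E\,\mathcal Te^{\langle iu+\tilde h,X\rangle}|\le2\|\mathcal T\|e^{C|\tilde h|^2}\,\mathbf E_a\Theta_a(u),\tag{8.5}$$
where
$$\Theta_a(u)=\exp\Big(-\frac{\sigma^2|u|^2}8-c\sum_j\|a(u+u_0)_j\|_{\mathbb R/\mathbb Z}^2\Big).$$

We take $\tilde h=\sum h_C$. By (7.1), averaging $e^{C|\tilde h|^2}$ over the Gaussian vectors $g$ costs $e^{O(k)}$. So it suffices to bound, for fixed $a$,
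$$\Sigma_k=\sum\int\Theta_a(u)\prod_Cd\nu_C.$$
The sum is over $\mathcal S$, the choices of terms (weighted by the moduli of their coefficients), and the ways of grouping the points into clusters. The integral is restricted to positions that produce the given grouping.

By (8.2)–(8.4), the Gaussian factor alone gives $\Sigma_k\le(\delta^{-C}n)^k/k!$. If $k<\delta^{300}n$, this is at most $\delta^k\exp(\delta^{200}n)$, and we are done.

Let $k\ge\delta^{300}n$. On the region where $\Theta_a(u)\le e^{-2\ell^2k}$ we have $\Theta_a\le e^{-\ell^2k}\Theta_a^{1/2}$. By the same estimate, this region contributes at most $\delta^k\exp(\delta^{200}n)$.

On the remaining region Lemma 7.2 applies, with $R_C\lesssim1+|t_C|$. For the vector $\hat u$ that it provides, put
$$\Delta_C=\|f_{\varpi(u_C(t_C)-\hat u)}\|_C.$$
By (8.4), $\sum\Delta_C^2\lesssim k$ and $\sum\sigma^2|t_C|^2\lesssim k$. With $M=10^8$, the AM–GM inequality gives
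$$\prod_C(1+\Delta_C)^M(1+\sigma|t_C|)^3\le\ell^{O(k)}.$$
We insert this and the lower bound on $\mathfrak p(\hat u)$, and sum over $\hat u$. The remaining region contributes at most
$$\ell^{O(k)}\sup_{\hat u}\sum\prod_C\mathcal I_C,\qquad\mathcal I_C=\int\Big(\frac{1+\sqrt\eta|t|}{1+\sigma|t|}\Big)^3(1+\Delta_C)^{-M}d\nu_C.\tag{8.6}$$
The supremum is over those $\hat u$ that are provided for at least one $u$ in the region.

Fix such a $\hat u$. Call $J\in\mathcal J$ *hot* if $q_J(f_{\varpi\hat u})>1$. There are $\lesssim k$ hot intervals. Indeed, take a corresponding $u$ and discard the $O(k)$ intervals within distance $D$ of its clusters. By (1.3) and Lemma 7.1(b), the sum of $q_J(f_{\varpi\hat u})$ over the other intervals is $\lesssim k$.

### 8.4 The contribution of one cluster

**Lemma 8.1.** *A cluster with $d$ points has $\mathcal I_C\le\delta^{0.1d}$. If none of its intervals is hot, then $\mathcal I_C\lesssim\mathfrak m_C+\delta^{1000}$. If in addition it has a balanced function, then $\mathcal I_C\lesssim\delta^{1000}$.*

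*Proof.* A low-frequency part treated in Section 8.2 contributes $\lesssim\delta^{1000}$, so we may ignore it.

If no interval of $C$ is hot, Lemma 7.1(c) gives $1+|t|\lesssim1+\Delta_C$. This proves the second claim. It also proves the third, since then only $|t|>t_*$ remains.

In general, Lemma 7.1(c) shows that for fixed nodes and $R\ge1$, the set $\{t:\Delta_C\le R\}$ has diameter $\lesssim R$. Hence
$$\mathcal I_C\lesssim(\sqrt\eta/\sigma)^3\mathfrak m_C\le\delta^{-1.54}\mathfrak m_C.$$
By (8.2), this proves the first claim except for a single zero.

For a single zero we also gain from the integration over its real part. Integration by parts gives
$$|\hat\Psi(\mathbf s,t'')|\lesssim(1+\beta|t''|)^{-1}\varrho(y),\qquad\int\varrho(y)\,dy\lesssim\delta^{0.999}.$$
Fix $y$ and dyadic numbers $R,T,V\ge1$. Consider the pairs $(x,t)$ with $\Delta_C\le R$, $1+|t|\asymp T$ and $1+|t''|\asymp V$.

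Let $(x,t)$ and $(\tilde x,\tilde t)$ be two such pairs with $|x-\tilde x|\le1$, and put $s=x+iy$, $\tilde s=\tilde x+iy$. By Newton's interpolation formula, the difference of their vectors $u_C$ is $u_{(s,s,\tilde s,\tilde s)}(t^\circ)$, where
$$t^\circ_2=t''-\tilde t''-(\tilde x-x)\tilde t'.$$
Lemma 7.1(c) gives $|t^\circ|\lesssim R$. So the possible values of $x$ have measure $\lesssim\min(1,(R+V)/T)$. For each $x$, the possible values of $t$ have volume $\lesssim R^4$. Summing over $R$ and over $V\ll T$, we get
$$\mathcal I_C\lesssim\delta^{0.999}\sum_{T\text{ dyadic}}\log(2T)\min\Big(1,\frac1{\beta T}\Big)\Big(\frac{1+\sqrt\eta T}{1+\sigma T}\Big)^3\lesssim\delta^{0.999}\,\frac{\eta^{3/2}}{\sigma^2\beta_0}\le\delta^{0.12}.\qquad∎$$

### 8.5 Conclusion

Split $\mathcal S$ into maximal runs of adjacent intervals. Each cluster lies within one run, so the summand in (8.6) factors over runs. A run of length $j$ carries at least $j$ points, and admits $e^{O(j)}$ choices of terms and groupings.

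By Lemma 8.1, a run of length $j$ that contains a hot interval contributes at most $\delta^{0.09j}$. There are $\lesssim jk$ possible positions for such a run.

In a run with no hot interval, every cluster with $d$ points has $\mathcal I_C\le\delta^{0.6d}$. Moreover, for any one term in the run, the product of the $\mathcal I_C$ is $\lesssim$ the size of that term:

- For a marker, or a monomial with a balanced function, this is Lemma 8.1 and (8.2).
- For a monomial of degree above $200$, it follows from $\delta^{0.6\cdot201}\le\delta^{110}$.
- For any other monomial, apply (8.2) to the cluster containing its first point.

With $c=10^{-7}$, such a run therefore contributes at most
$$\ell^{O(j)}\min(\mu,\delta^{0.6j})\le\delta^{-0.001}\mu\,\delta^{3cj}.$$
Here we use the first entry of the minimum for $j\le1000$. For $j>1000$ we use the second, together with $\mu\ge\delta^{101}$.

Multiply the contribution of each run of length $j$ by $\delta^{-2cj}$, and drop the constraints between different runs. The sum in (8.6) is then at most
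$$\delta^{2ck}\exp\Big(\sum_{j\ge1}\big(\ell^{O(1)}jk\,\delta^{0.08j}+n\delta^{-0.001}\mu\,\delta^{cj}\big)\Big)\le\delta^{2ck}\exp(k+\delta^{-0.001}\mu n).$$
Since $\ell^{O(k)}\le\delta^{-ck/2}$, Theorem 3.3 follows. ∎

## Appendix A. Proof of Lemma 2.3

We combine stability of zeros with concentration of measure, as in [NZ]. For an entire function $g$, let $Y(g)=\sum_p\kappa_2(\operatorname{Im}p,g'(p))$, summed over the zeros of $g$ in the blocks. The derivatives of $\kappa_2$ of order $j\le3$ are $O(\delta^{0.995-0.003j})$.

**Stability.** Let $g$ and $\tilde g$ each have the form $f_v+\text{constant}$. We claim that
$$\sum_Iq_I(g)\ll n\ \text{ and }\ \sum_Iq_I(g-\tilde g)\ll\delta^{0.1}n\quad\Longrightarrow\quad|Y(g)-Y(\tilde g)|\le\delta^{1.004}n.\tag{A.1}$$
Discard the first and last blocks, and the blocks with $q_I(g)>\delta^{-0.01}$ or $q_I(g-\tilde g)>\delta^{0.09}$. There are $O(\delta^{0.01}n)$ of these. By Lemma 2.2, the sum of $|\kappa_2|$ over their zeros is $\lesssim\delta^{1.005}n$.

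Near the other blocks, the second derivatives are $O(\delta^{-0.005})$, while $g-\tilde g$ and its derivative are $O(\delta^{0.045})$. By Rouché's theorem, each zero there of either function with derivative of modulus at least $\beta_1$ has a unique partner zero of the other function within distance $\delta^{0.04}$. The derivatives at the two zeros differ by $O(\delta^{0.035})$, so the values of $\kappa_2$ differ by $O(\delta^{1.02})$. There are at most $2n$ pairs, and (A.1) follows.

**Concentration.** By the bounded differences inequality, with probability at least $1-2\exp(-c\delta^{0.2}n)$ the vector $\xi$ is within Hamming distance $\delta^{0.1}n$ of both the set where $Y(f_\xi)$ is at most its median and the set where it is at least its median. Also $|\gamma|^2\le4N$ with probability at least $1-e^{-cn}$. Since $|Y|\le n$ always, (A.1) shows that
$$Y_2=\mathbf EY(f_\xi)+O(\delta^{1.004}n)$$
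with the required probability.

**The mean.** Let $\phi$ be a fixed smooth probability density on the unit disc, rescaled to radius $\delta^{0.05}$. By (A.1) and the area formula, $Y(f_\xi)$ is within $\delta^{1.004}n$ of
$$\int\phi(\alpha)Y(f_\xi-\alpha)\,d\alpha=\int_D^{\pi n-D}\!\!\int\phi(f_\xi(s))\,|f_\xi'(s)|^2\,\kappa_2(y,f_\xi'(s))\,dy\,dx,\qquad s=x+iy.$$
As a function of $(f_\xi(s),f'_\xi(s))$, the integrand has third derivatives $\lesssim\delta^{0.745}$. By Lindeberg's method, replacing $\xi$ by $\gamma$ changes its expectation by $\lesssim\delta^{0.745}n^{-1/2}\ll\delta^{1.24}$.

On the domain of integration, the covariance of $(f_\gamma(s),f_\gamma'(s))$ is within $O(1/D)$ of that of two independent circular complex Gaussians with variances $1$ and $1/3$. So its density at $(\alpha,w)$, for $|\alpha|\le\delta^{0.05}$, is
$$3\pi^{-2}e^{-3|w|^2}+O(D^{-1}e^{-|w|^2}).$$
We have $\int|\kappa_2|\,dy\ll\delta/|w|$ for all $w$, and $\int\kappa_2\,dy=(2+O(1/\ell))\delta/|w|$ for $2\beta_1\le|w|\le D^2$. Therefore
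$$\mathbf EY(f_\xi)=(1+O(1/\ell))\,\pi n\cdot2\delta\cdot\frac3{\pi^2}\int_{\mathbb C}|w|e^{-3|w|^2}dw=(1+O(1/\ell))\sqrt{\frac\pi3}\,\delta n.\qquad∎$$
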